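\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}
\newtheorem{rem}[prop]{\it Remark}
\newtheorem{emp}[prop]{}

\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hX}{\hat{X}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\Xs}{X^{\mathrm{sm}}}
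\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\mult}{\mathrm{mult}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Projective spaces and rational curves through one point]{Characterization of projective spaces by rational curves through one point}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a complex Fano variety of dimension $n$, with arbitrary singularities, is $\bP^n$ as soon as it has one point through which all rational curves have anti-canonical degree greater than $n$. This removes the multiplicities from the characterization of $\bP^n$ by Seshadri constants due to Liu and Zhuang. We deduce that every log canonical Fano variety other than $\bP^n$ is chain connected by rational curves of degree at most $n$, and that its anti-canonical Seshadri constant along any subscheme is at most $n$.
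\end{abstract}

\maketitle

\section{Introduction}

Since Mori's work \cite{mori}, a basic way to recognize the projective space has been to look at the degrees of its rational curves. Cho, Miyaoka and Shepherd-Barron \cite{cmsb} (see also \cite{keb}) proved that a uniruled projective manifold of dimension $n$ is $\bP^n$ if the rational curves through a general point have anti-canonical degree at least $n+1$. For singular varieties there are two kinds of results, each with a stronger hypothesis. The first kind bounds the degrees of rational curves everywhere on the variety. After work of Chen and Tseng \cite{ct} on mild singularities, Fujino, Jovinelly, Lehmann and Riedl \cite{fjlr} showed that a log canonical pair with an extremal ray of length greater than $n$ is $\bP^n$. Such a ray is contracted to a point, so their assumption concerns every rational curve. The second kind looks at a single point $p$, but asks that $(-K_X\cdot C)/\mult_pC$ be large. Liu and Zhuang \cite[Theorem 2]{lz} proved that a klt Fano variety is $\bP^n$ if the Seshadri constant $\epsilon(-K_X,p)$ exceeds $n$ at some smooth point, which extends the smooth case treated by Bauer and Szemberg \cite{bs}. Zhuang then removed the restriction on singularities \cite{zhu} and on the characteristic \cite{zhup}.

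In this paper we prove that, over $\bC$, one point is enough and the multiplicities are not needed. By a \emph{pair} $(X,\Delta)$ we mean a normal complex projective variety $X$ with an effective $\bQ$-divisor $\Delta$ such that $K_X+\Delta$ is $\bQ$-Cartier. Nothing else is assumed about the singularities.

\begin{defn}
Let $L$ be a $\bQ$-Cartier $\bQ$-divisor on a projective variety $X$. The \emph{length} of $L$ at a point $p\in X$ is
\[
 l(L,p):=\inf\{(L\cdot C)\mid C\subseteq X\textrm{ is a rational curve containing }p\}.
\]
\end{defn}

For ample $L$, the Seshadri constant $\epsilon(L,p)$ is the infimum of $(L\cdot C)/\mult_pC$ over all curves through $p$. Hence $\epsilon(L,p)\le l(L,p)$, and the following theorem contains \cite[Theorem 2]{lz}.

\begin{thm}\label{mainthm}
Let $(X,\Delta)$ be a pair of dimension $n$ and let $L=-(K_X+\Delta)$. Assume one of the following:
\begin{enumerate}
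\item $L$ is ample and $l(L,p)>n$ for some, possibly singular, point $p\in X$;
\item $X$ is uniruled and $l(L,p)>n$ for a very general point $p\in X$.
\end{enumerate}
Then $X\cong\bP^n$ and $\deg\Delta<1$.
\end{thm}

Case (2) is the theorem of Cho, Miyaoka and Shepherd-Barron for arbitrary singularities. Case (1) says that on a Fano variety other than $\bP^n$ there is a rational curve of degree at most $n$ through \emph{every} point. For comparison, the optimal bend-and-break of \cite{jlr} gives a curve of degree at most $n+1$ through every point, and \cite{fjlr} gives a curve of degree at most $n$ somewhere. Quadrics show that the bound is sharp. So do some varieties whose Seshadri constants are at most $\frac{n+1}{2}$ (Example \ref{ex:quotient}).

With log canonical singularities these curves do more than cover the variety.

\begin{thm}\label{thm:chain}
Let $(X,\Delta)$ be a log canonical pair of dimension $n$ such that $L=-(K_X+\Delta)$ is ample. If $X\not\cong\bP^n$, then any two points of $X$ are joined by a chain of rational curves $C_i$ with $(L\cdot C_i)\le n$ for all $i$.
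\end{thm}

This allows us to replace the smooth point in \cite[Theorem 2]{lz} by any subscheme. For a closed subscheme $\emptyset\ne Z\subsetneq X$, let $\sigma:\mathrm{Bl}_ZX\to X$ be the blow-up and $E=\sigma^{-1}(Z)$ the exceptional Cartier divisor, and set $\epsilon(L,Z)=\sup\{x\mid\sigma^*L-xE\textrm{ is ample}\}$.

\begin{cor}\label{cor:subscheme}
Let $(X,\Delta)$ be a log canonical pair of dimension $n$ such that $L=-(K_X+\Delta)$ is ample. If $\epsilon(L,Z)>n$ for some closed subscheme $\emptyset\neq Z\subsetneq X$, then $X\cong\bP^n$ and $Z$ is a reduced linear subspace.
\end{cor}

When $Z$ is a Cartier divisor this is a criterion of Kobayashi--Ochiai type \cite{ko}. Both Theorem \ref{thm:chain} and Corollary \ref{cor:subscheme} fail for pairs that are not log canonical (Example \ref{ex:nonlc}).

\medskip

Here is an outline of the proofs. Theorem \ref{mainthm} is proved in Section \ref{sec2}. As in \cite{zhu}, a terminal modification and a minimal model program reduce it to terminal Fano varieties of Picard number one. We first join two general points by a rational curve of degree $n+1$, which we call a line (Proposition \ref{prop:twopoints} and Lemma \ref{lem:lines}). This is also the first step in \cite{fjlr}, and from there and \cite{jlr} we take the idea of deforming a curve with so many points fixed that it cannot break at all of them. In \cite{fjlr} the lines cannot degenerate, so that \cite[Theorem 4.2]{cmsb} applies. For us a line could a priori split into a curve of degree greater than $n$ and some curves of small degree away from the general point, and this is the main difficulty. We exclude it by proving an inequality in codimension one on the space of conics through three points, extending it by normality, and restricting it to pairs of lines (Lemma \ref{lem:conics} and Proposition \ref{prop:finite}). We then show that a line depends polynomially on its $1$-jet (Proposition \ref{prop:linear}); this takes the place of \cite[Theorem 4.2]{cmsb}. It follows that $X$ is a finite quotient of $\bP^n$, and a pigeonhole argument shows that the group is trivial.

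In Section \ref{sec3} we deduce Theorem \ref{thm:chain} and Corollary \ref{cor:subscheme}, following the strategy of \cite{cam,kmm} but producing the horizontal curves by a minimal model program. Section \ref{sec4} contains examples.

\section{Proof of Theorem \ref{mainthm}}\label{sec2}

\subsection{Degenerations of maps}\label{sec2.1}

Let $X\subseteq\bP(V)$ be a projective variety of dimension $n\ge1$ over an algebraically closed field $\Bbbk$ of any characteristic. Here $\bP(V)$ is the space of lines in $V$, and degrees are taken with respect to $\cO(1)$. A \emph{rational chain} is a nonzero connected effective $1$-cycle with rational components. Let $X_e\subseteq X$ be the union of the rational chains of degree at most $e$, and let $Z_e\subseteq X\times X$ be the set of pairs of points that lie on one such chain. These chains form a proper family (see \cite[II.2]{kol96}, or use stable maps). Hence $X_e$ and $Z_e$ are closed, and when $X$ moves in a family they are the fibers of closed subsets.

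Fix a smooth projective curve $\Gamma$. A \emph{quasi-map} of degree $\delta$ is an invertible subsheaf $q:\cA\hookrightarrow V\otimes\cO_\Gamma$ of degree $-\delta$. Quasi-maps are parametrized by a projective Quot scheme $Q_\delta$. Write $\sum e_t[t]$ for the divisor of zeros of $q$. The points $t$ with $e_t>0$ are the \emph{base points} of $q$. Removing them gives a morphism $f_q:\Gamma\to\bP(V)$ of degree $\delta-\sum e_t$, and $q$ is determined by $f_q$ and $\sum e_t[t]$.

\begin{lem}\label{lem:bubble}
Consider a family of quasi-maps over $\Bbbk[[s]]$ whose generic member is a morphism to $X$, and let $t$ be a base point of the special member $q$. Let $B_t\subseteq X$ be the fiber over $(t,0)$ of the closure of the graph of $\Gamma\times\Spec\Bbbk[[s]]\dashrightarrow X$. Then $B_t$ is the support of a rational chain of degree $e_t$, and $f_q(t)\in B_t$.
\end{lem}

\begin{proof}
Resolve the map by blowing up points. Let $\Gamma'$ be the strict transform of the special fiber and $\Phi$ the part of the new special fiber that lies over $t$, with multiplicities. Then $\Phi$ is a tree of rational curves meeting $\Gamma'$, and $B_t$ is its image. The pull-back of $\cO(1)$ is $\cA^{-1}(-\Xi)$ for an exceptional divisor $\Xi$, whose part $\Xi_t$ over $t$ satisfies $(\Xi_t\cdot\Gamma')=e_t$. Since $(\Xi_t\cdot(\Gamma'+\Phi))=0$, the degree of $\Phi$ is $-(\Xi_t\cdot\Phi)=e_t$.
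\end{proof}

By a \emph{family} of degree $\delta$ we mean an irreducible locally closed subset $M\subseteq\Mor(\Gamma,X)$ of maps of degree $\delta$. Given $M$ and $k\ge1$, let
\[
 W\subseteq Q_\delta\times(\Gamma\times X)^k
\]
be the closure of the set $W^\circ$ of points $(f,(t_i,f(t_i))_{i=1}^k)$ with $f\in M$ and $t_i\in\Gamma$. It is irreducible of dimension $\dim M+k$. Let $\rho:W\to(\Gamma\times X)^k$ be the projection.

Let $(q,(t_i,p_i))$ be a point of $W$. If $t_i$ is not a base point, then $p_i=f_q(t_i)$. If it is, then Lemma \ref{lem:bubble}, applied to an arc with generic point in $W^\circ$, gives a rational chain of degree $e_{t_i}$ through $p_i$ and $f_q(t_i)$. Let $D\subseteq W$ be the locus where $t_1$ is a base point. On $W$ the map $\cA|_{t_1}\to V$ factors through the line $p_1$. Thus $D$ is the zero set of a section of a line bundle, and it has pure codimension one.

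Now fix a number $\lambda>0$, a closed set $Z\subseteq X\times X$ and a nonempty open set $U\subseteq X$ such that
\begin{equation}\label{eq:U}
\begin{gathered}
\textrm{every rational curve meeting $U$ has degree at least $\lambda$,}\\
\textrm{and $\{x\}\times X\not\subseteq Z$ for all $x\in U$.}
\end{gathered}
\end{equation}
For a point $(q,(t_i,p_i))\in W$ with distinct $t_i$, we give each base point $t$ of $q$ the weight
\[
c_t=\begin{cases}
n&\textrm{if $t=t_i$ and $(f_q(t_i),p_i)\notin Z$},\\
n-1&\textrm{if $t=t_i$ and $(f_q(t_i),p_i)\in Z$},\\
1&\textrm{if $t\notin\{t_1,\dots,t_k\}$ and $e_t\ge\lambda$},\\
0&\textrm{if $t\notin\{t_1,\dots,t_k\}$ and $e_t<\lambda$}.
\end{cases}
\]

\begin{lem}\label{lem:count}
Let $M$ be a family of degree $\delta$ whose members meet $U$.
\begin{enumerate}
\item If $\dim M>nk$, then $D$ has an irreducible component $D'$ with $\rho(D')=\rho(W)$.
\item Suppose that $k\lambda>\delta$. Let $D'$ be any irreducible component of $D$ with $\rho(D')=\rho(W)$, and compute $e_t$ and $c_t$ at a general point of $D'$. Then there is a family $M'$ of degree $\delta-\sum e_t$, whose members meet $U$, such that
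\[
 \dim M'\ge\dim M-1-\sum c_t.
\]
If the members of $M$ cover a dense subset of $X$, so do those of $M'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The fiber of $\rho$ through a point of $W^\circ$ has dimension at least $\dim M-nk>0$ at that point. Let $T$ be a complete irreducible curve in the fiber through that point. If $T\cap D=\emptyset$, then the evaluation $\Gamma\times T\dashrightarrow X$ is a morphism near $\{t_1\}\times T$ and contracts this curve. By the rigidity lemma $f_q$ is then independent of the point of $T$. This is impossible, since $T\cap W^\circ$ injects into $M$. Hence $\rho(D)\supseteq\rho(W^\circ)$, which proves (1).

(2) As $\rho(D')=\rho(W)$, at a general point of $D'$ the $t_i$ are distinct and the $p_i$ lie in $U$. So $e_{t_i}\ge\lambda$ whenever $t_i$ is a base point. Since $k\lambda>\delta$, some $t_i$ is not a base point, and $f_q(t_i)=p_i\in U$ for this $i$. After replacing $D'$ by a variety that is dominant and quasi-finite over it, we may assume that the base points and $f_q$ vary algebraically, and that the multiplicities and the case in the definition of each $c_t$ are constant. Let $M'$ be a dense locally closed subset of the set of all $f_q$. Its members meet $U$. They cover a dense subset of $X$ if the points $p_i$ do.

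It remains to see that the fibers of $q\mapsto f_q$ on $D'$ have dimension at most $k+\sum c_t$, because $\dim D'=\dim M+k-1$. Fix $f=f_q$. Up to finitely many choices, a point of the fiber is determined by the pairs $(t_i,p_i)$ and by the remaining base points. If $t_i$ is not a base point, then $(t_i,p_i)=(t_i,f(t_i))$ depends on one parameter. If it is, then $(t_i,p_i)$ depends on at most $n+1$ parameters. If moreover $(f(t_i),p_i)\in Z$, it depends on at most $n$ parameters: this condition defines a proper closed subset of $\Gamma\times X$ by \eqref{eq:U}, as $f$ meets $U$. Any other base point $t$ depends on at most one parameter. If $e_t<\lambda$, then $f(t)\notin U$ by Lemma \ref{lem:bubble}, which leaves finitely many choices for $t$. Adding up gives the bound.
\end{proof}

\begin{prop}\label{prop:twopoints}
Let $X\subseteq\bP(V)$ be a normal complex projective variety of dimension $n$ with $\cO_X(1)\cong\cO_X(-mK_X)$ for some $m>0$. Then $X_{mn}=X$ or $Z_{m(n+1)}=X\times X$.
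\end{prop}

\begin{proof}
Suppose that both fail. Put $\lambda=mn+1$ and $Z=Z_{m(n+1)}$, and let $U$ be the set of $x\notin X_{mn}$ with $\{x\}\times X\not\subseteq Z$. Then $U$ is open and nonempty, and \eqref{eq:U} holds. Let $\Gamma\subseteq\Xs$ be a general complete intersection curve, of genus $g$. Choose $x\in\Gamma\cap U$ and $x'\in X$ with $(x,x')\notin Z$. Spread out $X$, $\Gamma$, $x$, $x'$ over a finitely generated $\bZ$-algebra and pass to the geometric fiber over a general closed point. The conditions $x\notin X_{mn}$ and $(x,x')\notin Z_{m(n+1)}$ are open, so they persist. Defining $Z$ and $U$ in the same way on this fiber, we may thus assume that the ground field is the algebraic closure of a finite field, that $\Gamma$ lies in $\Xs$ and meets $U$, and that $\deg T_X|_\Gamma=\frac1m\deg\Gamma$.

Set
\[
 \kappa=\frac{n+1}{m(n+1)+1},\qquad\textrm{so that}\qquad\frac n\lambda\le\kappa<\frac1m.
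\]
Compose the inclusion of $\Gamma$ with powers of a Frobenius endomorphism. By \cite[II.1.2]{kol96} we get families of arbitrarily large degree $\delta$ and of dimension at least $\frac\delta m+n(1-g)$, whose members meet $U$. So there are families whose members meet $U$ and which satisfy
\begin{equation}\label{eq:large}
 \dim M>\kappa\delta+n.
\end{equation}
Choose one with $\delta$ minimal, and let $k=\lfloor\delta/\lambda\rfloor+1$. Then $k\lambda>\delta$ and $nk\le\kappa\delta+n<\dim M$, so Lemma \ref{lem:count} provides a family $M'$ of degree $\delta'=\delta-\sum e_t<\delta$.

Let $t=t_i$ be a base point. If $(f_q(t_i),p_i)\in Z$, then $\kappa e_t\ge\kappa\lambda\ge n$. Otherwise $e_t\ge m(n+1)+1$ and $\kappa e_t\ge n+1$. In both cases $\kappa e_t\ge c_t+1$. The other base points satisfy $\kappa e_t\ge c_t$. Since $t_1$ is a base point,
\[
 \dim M'\ge\dim M-\kappa\sum e_t>\kappa\delta'+n.
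\]
Thus $M'$ satisfies \eqref{eq:large}, contrary to the minimality of $\delta$.
\end{proof}

\subsection{Lines and conics}\label{sec2.2}

From now on we work over $\bC$. In this subsection and the next we assume:
\begin{equation}\label{eq:setup}
\begin{gathered}
\textrm{$X$ is a $\bQ$-factorial terminal Fano variety of Picard number one,}\\
\textrm{$n=\dim X\ge2$, and $l(-K_X,p)>n$ for very general $p\in X$.}
\end{gathered}
\end{equation}
Embed $X\subseteq\bP(V)$ by $|-mK_X|$, with $m$ so large and divisible that the affine cone $\hX\subseteq V$ is normal. Let $\hX^\circ\subseteq\hX\setminus\{0\}$ be the preimage of $\Xs$, and put
\[
 d=m(n+1).
\]
A \emph{line} is a morphism $h:\bP^1\to\Xs$ with $h^*T_X\cong\cO(2)\oplus\cO(1)^{\oplus(n-1)}$. Lines are immersions of degree $d$. Let $Z\subseteq X\times X$ be the closure of the set of pairs that lie on a rational chain of degree at most $d$ whose components all have degree less than $d$.

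\begin{lem}\label{lem:lines}
Lines exist, and $Z\ne X\times X$. Moreover, a family of maps $\bP^1\to X$ of degree $\delta$ whose members cover a dense subset of $X$ has dimension at most $\frac\delta m+n$.
\end{lem}

\begin{proof}
Let $\mu:\tX\to X$ be a resolution that is an isomorphism over $\Xs$. As $X$ is terminal and $\bQ$-factorial, $K_{\tX}=\mu^*K_X+R$, where $R$ is effective with support $\mu^{-1}(\mathrm{Sing}\,X)$. A general member $f$ of a covering family lifts to a map $\tilde f$ with $\tilde f^*T_{\tX}$ globally generated \cite[II.3.10]{kol96}. So the family has dimension at most $\deg\tilde f^*T_{\tX}+n\le\frac\delta m+n$.

By \eqref{eq:setup} we have $X_{mn}\neq X$. Hence by Proposition \ref{prop:twopoints} a very general pair of points lies on a rational chain of degree at most $d$. Take any such chain. A component through either point has degree greater than $mn\ge\frac d2$, so a single component $C$ contains both points. The normalization of its strict transform $\tilde C$ is very free \cite[II.3.11]{kol96}. Therefore
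\[
 n+1\le(-K_{\tX}\cdot\tilde C)=\tfrac1m\deg C-(R\cdot\tilde C)\le n+1.
\]
So $\deg C=d$, the curve $C$ lies in $\Xs$, and its normalization is a line. In particular the constructible set whose closure is $Z$ misses a very general pair.
\end{proof}

Given points $p_1,p_2,p_3\in X$, consider the morphisms $f:\bP^1\to\Xs$ of degree $2d$ with
\[
 f(0)=p_1,\qquad f(1)=p_2,\qquad f(\infty)=p_3.
\]
Each of them is represented, uniquely up to a scalar, by a polynomial $F(t)=\sum_{j=0}^{2d}F_jt^j$ with $F_j\in V$. Let $S\subseteq V^{\oplus(2d+1)}$ be the closure of the set of these polynomials. Fix a lift $\hat p_1\in\hX\setminus\{0\}$ of $p_1$. Then $F_0=a\hat p_1$ for a regular function $a$ on $S$.

\begin{lem}\label{lem:conics}
There is a dense open set $\Omega\subseteq(\Xs)^3$ with the following property. If $(p_1,p_2,p_3)\in\Omega$, $\xi\in V^\vee$ and $1\le j<d$, then on each irreducible component $S'$ of $S$ the rational function $\xi(F_j)^d/a^{d-j}$ is integral over $\bC[S']$.
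\end{lem}

\begin{proof}
We first show that, for general $(p_1,p_2,p_3)$, the quasi-map $q$ given by a general point of any component of $S'\cap(a=0)$ satisfies
\begin{equation}\label{eq:generic}
 e_0=d\qquad\textrm{and}\qquad(f_q(0),p_1)\notin Z.
\end{equation}
We use Section \ref{sec2.1} with $\Gamma=\bP^1$, $k=3$, $\lambda=mn+1$ and the present $Z$. A set $U$ as in \eqref{eq:U} exists by Lemma \ref{lem:lines}, and $3\lambda>2d$ because $n\ge2$. Take an irreducible component of the space of maps $\bP^1\to\Xs$ of degree $2d$ for which $\rho$ is dominant, and let $M$ be its open subset of maps that meet $U$. Then $\dim M\ge\frac{2d}m+n$. Let $D'$ be a component of $D$ that dominates $(\bP^1\times X)^3$. By Lemmas \ref{lem:count} and \ref{lem:lines},
\[
 \frac{2d}m+n-1-\sum c_t\le\dim M'\le\frac{2d-\sum e_t}{m}+n,
\]
that is, $\sum(\frac{e_t}m-c_t)\le1$, where the sum is over the base points. Every term of this sum is positive, since $e_t>mn$ whenever $c_t>0$. If $(f_q(t_1),p_1)\in Z$, the term of $t_1$ alone is greater than $1$. Hence $(f_q(t_1),p_1)\notin Z$. This forces $e_{t_1}\ge d$ and $c_{t_1}=n$, and then the inequality gives $e_{t_1}=d$.

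There are finitely many $M$ and $D'$ to consider. The general fiber of $\rho$ is equidimensional, and each component of its intersection with $D$ meets any prescribed dense open subset of the union of the $D'$. The construction is invariant under $\mathrm{PGL}_2$, so we may use the fiber with $(t_1,t_2,t_3)=(0,1,\infty)$ and general $(p_1,p_2,p_3)$. Then $S'$ is the cone over a component of this fiber for some $M$, and $D$ is given by $a=0$. This proves \eqref{eq:generic} and defines $\Omega$.

Now suppose that $\xi(F_j)^d/a^{d-j}$ is not integral. Then it has a pole along a prime divisor of the normalization of $S'$, and this divisor maps onto a component of $S'\cap(a=0)$. Hence there is an arc $F\in S'(\bC[[s]])$ whose generic member is a morphism, whose special member $q$ satisfies \eqref{eq:generic}, and such that
\[
 v(F_j)<\Big(1-\frac jd\Big)v(a).
\]
Here $v$ is the $s$-adic valuation, and the valuation of a vector is the least valuation of its coordinates. By Lemma \ref{lem:bubble}, $B_0$ supports a rational chain of degree $d$ through $p_1$ and $f_q(0)$. As $(f_q(0),p_1)\notin Z$, it is an irreducible curve of degree $d$.

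Put
\[
 r=\max_{1\le i<d}\frac{v(a)-v(F_i)}{i}>\frac{v(a)}d>0.
\]
After extracting a root of $s$ we may assume that $r\in\bZ$. The coefficient of $u^i$ in $s^{-v(a)}F(s^ru)$ has valuation $v(F_i)+ri-v(a)\ge0$. This is zero for $i=0$ and for some $1\le i<d$, and it is positive for $i\ge d$. So the reduction $P(u)$ modulo $s$ is a polynomial with $1\le\deg P<d$. If $P$ defines a nonconstant map to $X$, then its image is a curve of degree less than $d$ contained in $B_0$. Otherwise $P$ is a scalar polynomial times a constant vector, so it has a zero $u_0\in\bC$, of multiplicity less than $d$. Lemma \ref{lem:bubble}, applied to $s^{-v(a)}F(s^ru)$ at $u_0$, then gives a rational chain of degree less than $d$. This chain is also contained in $B_0$, because $(u,s)\mapsto(s^ru,s)$ sends $(u_0,0)$ to $(0,0)$. Both cases contradict the description of $B_0$.
\end{proof}

Let $\cL$ be the variety of polynomials $H(u)=\sum_{j=0}^dH_ju^j$, $H_j\in V$, that represent lines. It is a $\bC^*$-bundle over the space of lines, so it is smooth of pure dimension $2n+2$. Let $\cE\subseteq V\otimes\cO_{\Xs}(1)$ be the bundle of tangent spaces of $\hX^\circ$, twisted by $\cO(1)$. It is an extension of $T_X$ by $\cO$. For a line $h$, the two partial derivatives of the homogenization of $H$ span a subbundle $\cO(1)^{\oplus2}\subseteq h^*\cE$, and the quotient is the normal bundle $\cO(1)^{\oplus(n-1)}$. Thus
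\begin{equation}\label{eq:E}
 h^*\cE\cong\cO(1)^{\oplus(n+1)}.
\end{equation}
The tangent space of $\cL$ at $H$ is $H^0(h^*\cE)$, and by \eqref{eq:E} a section that vanishes on a divisor of degree two is zero. Consequently the maps
\begin{equation}\label{eq:etale}
 (H_0,H_d):\cL\to\hX^\circ\times\hX^\circ\qquad\textrm{and}\qquad(H_0,H_1):\cL\to T\hX^\circ
\end{equation}
are \'etale. For $\hat p\in\hX^\circ$ let $\cL_{\hat p}=\{H\in\cL\mid H_0=\hat p\}$. The next proposition expresses the fact that lines through a general point do not break.

\begin{prop}\label{prop:finite}
Let $p\in X$ be a general point and $\hat p\in\hX^\circ$ a lift. View $\bC[\cL_{\hat p}]$ as a $\bC[\hX]$-algebra through $H_d$. Then the coordinates of $H_1,\dots,H_d$ are integral over $\bC[\hX]$.
\end{prop}

\begin{proof}
Let $p$ be in the image of the first projection of $\Omega$. Fix $\xi\in V^\vee$ and $1\le j<d$. By \eqref{eq:etale}, the rational functions on $\cL_{\hat p}$ form a finite \'etale $\bC(\hX)$-algebra. Let $\chi\in\bC(\hX)$ be a nonzero coefficient of the characteristic polynomial of $\xi(H_j)$. It suffices to show that $\chi\in\bC[\hX]$. The substitution $H(u)\mapsto H(bu)$ shows that $\chi$ is homogeneous, so $\chi$ is a rational section of some $\cO_X(i)$. Since $\hX$ is normal, we have to show that this section has no poles.

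Suppose that its polar divisor is nonzero. It is then ample by \eqref{eq:setup}, so every line meets it. Let $g$ be a general line in some component of the space of lines, represented by $G\in\cL$. By \cite[II.3.7]{kol96}, $g$ avoids the intersection of the zero and polar divisors of $\chi$. By \eqref{eq:etale}, its generic point lies outside these divisors and in the open set of $X$ over whose cone $\cL_{\hat p}\to\hX$ is finite, and $(p,g(t),g(t'))\in\Omega$ for general $t,t'$. After reparametrizing $g$ we may therefore assume that $\chi(G(s))$ has a pole at $s=0$ and that
\[
 (p_1,p_2,p_3):=(p,g(1),g(\infty))\in\Omega.
\]
We take $\hat p_1=\hat p$. Let $K$ be an algebraic closure of $\bC(s)$. Up to sign, $\chi(G(s))$ is an elementary symmetric function of the values $\xi(H_j)$, where $H$ runs over the $K$-points of $\cL_{\hat p}$ with $H_d=G(s)$. We reach a contradiction by showing that each of these values is integral over $\bC[s]$.

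Fix such an $H$, and let $h$ be the corresponding line over $K$. Let $g_s$ be the line represented by $G(s+(1-s)t)$. Then $g_s(0)=h(\infty)$, $g_s(1)=p_2$ and $g_s(\infty)=p_3$. Let $\cC$ be the blow-up of $\bP^1\times\Spec K[[w]]$ at $(t,w)=(0,0)$. Its special fiber $\cC_0$ has two components, with coordinates $t$ and $u=t/w$, which meet at $t=0$, $u=\infty$. The maps $g_s$ and $h$ glue to a morphism $f_0:\cC_0\to\Xs$. The three sections $t=0,1,\infty$ of $\cC$ meet $\cC_0$ in a divisor $\Sigma$ made of the points $u=0$, $t=1$ and $t=\infty$, which $f_0$ sends to $p_1,p_2,p_3$. The sheaf $f_0^*T_X(-\Sigma)$ is an extension of $g_s^*T_X(-2)$ by $h^*T_X(-2)$, so its $H^1$ vanishes. By \cite[II.1.7]{kol96}, $f_0$ extends to a morphism $\cC\to\Xs$ that contracts the three sections to $p_1,p_2,p_3$.

The pull-back of $\cO_X(1)$ has degree $d$ on both components of $\cC_0$. So this morphism is given by a polynomial $F\in V\otimes K[[w]][t]$ of degree at most $2d$ in $t$, with coordinates in the ideal $(t,w)^d$. After scaling $F$ we have
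\[
 F(t)\equiv t^d\,G(s+(1-s)t),\qquad w^{-d}F(wu)\equiv H(u)\pmod w.
\]
Indeed, both congruences hold up to scalars, and the scalars agree because $H_d=G(s)$. The second congruence says that $F_j=w^{d-j}(H_j+O(w))$ and $a=w^d(1+O(w))$. Hence $\xi(F_j)^d/a^{d-j}$ lies in $K[[w]]$ and has constant term $\xi(H_j)^d$.

Now $F$ is a $K((w))$-point of $S$ with $a\ne0$. By Lemma \ref{lem:conics}, $\xi(F_j)^d/a^{d-j}$ satisfies a monic equation whose coefficients are polynomials over $\bC$ in the coordinates of $F_0,\dots,F_{2d}$. Modulo $w$ these coordinates lie in $\bC[s]$, by the first congruence. So $\xi(H_j)^d$, and with it $\xi(H_j)$, is integral over $\bC[s]$.
\end{proof}

\subsection{The terminal case}\label{sec2.3}

We keep the notation of Section \ref{sec2.2}.

\begin{prop}\label{prop:linear}
Let $\hat y\in\hX^\circ$ be a point with $\cL_{\hat y}\ne\emptyset$. Then for $1\le j\le d$ there is a homogeneous polynomial map $P_j:T_{\hat y}\hX\to V$ of degree $j$ such that $H_j=P_j(H_1)$ for all $H\in\cL_{\hat y}$.
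\end{prop}

\begin{proof}
Choose a line $g$ given by a homogeneous map $G:\bC^2\to\hX$ of degree $d$ whose image contains $\hat y$. Let
\[
 \cN=\{(z,H)\in(\bC^2\setminus\{0\})\times\cL\mid H_0=G(z)\}.
\]
This is smooth over $\bC^2\setminus\{0\}$, and $\bC^*$ acts on it by $(z,H)\mapsto(bz,b^dH)$. The invariant functions form a torsion free quasi-coherent sheaf of algebras $\cF$ on $\bP^1$. The sections of $\cF(i)$ are the functions of degree $i$ for this action. The coordinates of $H_j$ are sections of $\cF(d)$, so they define a map
\[
 \alpha_j:V^\vee\otimes\cO_{\bP^1}(-d)\to\cF.
\]
As $H_1\in T_{G(z)}\hX$, the map $\alpha_1$ factors through the quotient $g^*\cE^\vee$ of $V^\vee\otimes\cO(-d)$. The induced map $\Sym^j(g^*\cE^\vee)\to\cF$ is injective, because the second map in \eqref{eq:etale} is \'etale. Let $\cS_j$ be its image. By \eqref{eq:E}, $\cS_j$ is a direct sum of copies of $\cO(-j)$. We show by induction on $j$ that $\mathrm{Im}\,\alpha_j\subseteq\cS_j$. The proposition follows by evaluating at a point $z$ with $G(z)=\hat y$.

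The case $j=1$ is clear. Let $j\ge2$ and $\cR=\cS_j+\mathrm{Im}\,\alpha_j$. Give the coordinates of $H_i$ weight $i$. If $\Psi$ is a homogeneous equation of $X$, then the coefficient of $u^j$ in the identity $\Psi(H(u))=0$ expresses $d\Psi_{G(z)}(H_j)$ as a polynomial of weight $j$ in $H_1,\dots,H_{j-1}$ with coefficients in $\bC[z]$. By induction this is a section of a twist of $\cS_j$. Since $X$ is smooth along $g$, the differentials $d\Psi_{G(z)}$ generate the kernel of $V^\vee\otimes\cO(-d)\to g^*\cE^\vee$. Hence $\cR/\cS_j$ is a quotient of $g^*\cE^\vee\cong\cO(-1)^{\oplus(n+1)}$, and $(\cR/\cS_j)(j-1)$ is globally generated. Moreover $H^1(\cS_j(j-1))=0$. To get $\cR=\cS_j$ it is therefore enough to prove that
\[
 H^0(\bP^1,\cR(j-1))=0.
\]

A section is a function $\varphi$ on $\cN$ with $\varphi(bz,b^dH)=b^{j-1}\varphi(z,H)$. Locally in $z$, it is a polynomial of weight $j$ in $H_1,\dots,H_j$ whose coefficients are regular functions of $z$. Thus
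\begin{equation}\label{eq:weight}
 \varphi\big(bz,\,b^dH(u/b)\big)=b^{-1}\varphi(z,H).
\end{equation}
Fix a general $\hat p\in\hX^\circ$, and let $\cN'\subseteq\cN$ be defined by $H_d=\hat p$. It is \'etale over $\bC^2\setminus\{0\}$ by \eqref{eq:etale}, and it is preserved by the action in \eqref{eq:weight}. Apply Proposition \ref{prop:finite} to the reversed polynomials $u^dH(1/u)$. It shows that on $\cN'$ the coordinates of all $H_i$ are integral over $\bC[z]$. So the coefficients of the characteristic polynomial of $\varphi|_{\cN'}$ over $\bC(z)$ are regular on $\bC^2\setminus\{0\}$, that is, they are polynomials in $z$. By \eqref{eq:weight}, all of them except the leading one are homogeneous of negative degree, so they vanish. As $\cN'$ is reduced, $\varphi|_{\cN'}=0$. Finally $H_d:\cN\to\hX^\circ$ is smooth, so the union of the $\cN'$ for general $\hat p$ is dense in $\cN$. Hence $\varphi=0$.
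\end{proof}

\begin{thm}\label{thm:terminal}
If $X$ satisfies \eqref{eq:setup}, then $X\cong\bP^n$.
\end{thm}

\begin{proof}
Let $\hat y\in\hX^\circ$ be general and let $T=T_{\hat y}\hX\cong\bC^{n+1}$. By \eqref{eq:etale} and Proposition \ref{prop:linear}, $H\mapsto H_1$ identifies $\cL_{\hat y}$ with a dense open subset of $T$, and $H_d$ extends to a dominant map $P_d:T\to\hX$ which is homogeneous of degree $d$. By Proposition \ref{prop:finite} the coordinates on $T$ are integral over $\bC[\hX]$. So $P_d$ is finite, and it induces a finite surjective morphism
\[
 \pi:\bP^n\to X\qquad\textrm{with}\qquad\pi^*\cO_X(1)\cong\cO_{\bP^n}(d).
\]
Since $d=m(n+1)$, we get $\pi^*K_X\sim_\bQ K_{\bP^n}$, so the ramification divisor of $\pi$ is zero. By purity, $\pi$ is \'etale over $\Xs$. The complement of $\pi^{-1}(\Xs)$ in $\bP^n$ has codimension at least two, so $\pi^{-1}(\Xs)$ is simply connected and $\pi$ is Galois. The Galois group acts on $\bP^n$, which is the normalization of $X$ in $\bC(\bP^n)$. We show that this group is trivial.

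Suppose that it contains an element of prime order $r$. In suitable coordinates this element is $\mathrm{diag}(\zeta^{w_0},\dots,\zeta^{w_n})$, where $\zeta=e^{2\pi i/r}$ and the $\zeta^{w_i}$ are not all equal. These $n+1$ points cut the unit circle into at most $n+1$ arcs, one of which has length at least $\frac{2\pi}{n+1}$. After multiplying the matrix by a power of $\zeta$, we may thus choose the integers $w_i$ so that
\[
 \min_iw_i=0\qquad\textrm{and}\qquad1\le e:=\max_iw_i\le\frac{rn}{n+1}.
\]
For a point $x\in\bP^n$ with nonzero coordinates, the map $t\mapsto[t^{w_0}x_0:\dots:t^{w_n}x_n]$ has degree $e$ and passes through $x$. Its composition with $\pi$ is invariant under $t\mapsto\zeta t$, so it factors through $t\mapsto t^r$. We obtain a rational curve through $\pi(x)$ of anti-canonical degree at most $(n+1)e/r\le n$. This contradicts \eqref{eq:setup}. Hence $\pi$ is an isomorphism.
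\end{proof}

\subsection{The general case}\label{sec2.4}

The next lemma rests on an Izumi-type inequality, which is used for a similar purpose in \cite{zhu}.

\begin{lem}\label{lem:blowup}
Let $Y$ be a $\bQ$-factorial terminal projective variety and $g:Y\to\bP^n$ an extremal divisorial contraction. Then $l(-K_Y,p)\le n$ for general $p\in Y$.
\end{lem}

\begin{proof}
Let $E$ be the exceptional divisor and write $K_Y=g^*K_{\bP^n}+bE$. As $-E$ is $g$-ample, for sufficiently divisible $k$ the ideal $\mathfrak a=g_*\cO_Y(-kE)$ satisfies $\mathfrak a\cdot\cO_Y=\cO_Y(-kE)$. Let $\nu\ge1$ be the order of $\mathfrak a$ at the generic point of $g(E)$, and let $f$ be a local section of $\mathfrak a$ of order $\nu$ there. The divisor $\frac1\nu\mathrm{div}(f)$ has multiplicity at most $1$ near that point, so $(\bP^n,\frac1\nu\mathrm{div}(f))$ is canonical there \cite[3.14.1]{kol97}. Since $\mathrm{ord}_E(f)\ge k$, this gives $b\ge k/\nu$.

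Let $C$ be the strict transform of a line joining $g(p)$ to a point of $g(E)$. The ideal $\mathfrak a$ has order at least $\nu$ at this point, so $k(E\cdot C)\ge\nu$. Hence $(-K_Y\cdot C)=n+1-b(E\cdot C)\le n$.
\end{proof}

\begin{emp}[\emph{Proof of Theorem \ref{mainthm}}]
We first check that (1) implies (2). If $L$ is ample, the rational curves of $L$-degree at most $n$ sweep out a closed subset of $X$, and by (1) this subset is not $X$. Also $K_X$ has negative degree on a general complete intersection curve, so $X$ is uniruled by \cite{mm}.

Assume (2). If $n=1$ then $X\cong\bP^1$, so let $n\ge2$. Let $\phi:Y_0\to X$ be a terminal modification \cite[Theorem 1.33]{kol13}: thus $\phi$ is projective and birational, $Y_0$ is $\bQ$-factorial and terminal, and $K_{Y_0}$ is $\phi$-nef. Write $K_{Y_0}+\Delta_0=\phi^*(K_X+\Delta)$. By the negativity lemma \cite[Lemma 3.39]{km}, $\Delta_0$ is effective. A curve through a very general point is not contained in $\Delta_0$, so $l(-K_{Y_0},p)>n$ for very general $p$.

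As $Y_0$ is terminal and uniruled, $K_{Y_0}$ is not pseudo-effective. By \cite[Corollary 1.3.3]{bchm} there is a minimal model program
\[
 Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_r
\]
that ends with a Mori fiber space $Y_r\to B$. On a common resolution, the pull-back of $K_{Y_i}$ minus that of $K_{Y_{i+1}}$ is effective. Hence for every $i$
\begin{equation}\label{eq:mmp}
 l(-K_{Y_i},p)>n\quad\textrm{for very general }p\in Y_i.
\end{equation}
The general fiber of $Y_r\to B$ is a Fano variety of dimension $n-\dim B$. By Proposition \ref{prop:twopoints} (or by \cite{jlr}), it is covered by rational curves of anti-canonical degree at most $n-\dim B+1$. So $B$ is a point, and $Y_r\cong\bP^n$ by Theorem \ref{thm:terminal}.

Suppose that $r>0$. The last step is not a flip, since $Y_r$ has Picard number one. So it is a divisorial contraction, and Lemma \ref{lem:blowup} contradicts \eqref{eq:mmp}. Thus $Y_0\cong\bP^n$. The birational morphism $\phi$ is then finite, hence an isomorphism. Finally, for any $n\ge1$, a line through a very general point gives $n+1-\deg\Delta>n$.\qed
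\end{emp}

\section{Chains of rational curves}\label{sec3}

We use the optimal bound for the lengths of extremal curves, which comes from \cite{jlr}. The form below is the log canonical case of \cite[Theorem 2.1]{fjlr}; it holds at every point, and not only at general ones, by specialization.

\begin{lem}\label{lem:length}
Let $(S,\Delta_S)$ be a log canonical pair and $\theta:S\to B$ a projective morphism such that $-(K_S+\Delta_S)$ is $\theta$-ample. Let $F$ be a positive-dimensional irreducible component of a fiber of $\theta$. Then every point of $F$ lies on a rational curve $C\subseteq F$ with $(-(K_S+\Delta_S)\cdot C)\le\dim F+1$.\qed
\end{lem}

\begin{lem}\label{lem:horizontal}
Let $(X,\Delta)$ be a log canonical pair of dimension $n$ with $L=-(K_X+\Delta)$ ample. Let $X^0\subseteq X$ be open and let $\tau:X^0\to T$ be a proper surjective morphism with $0<\dim T<n$. Then there is a rational curve $C\subseteq X$ with $(L\cdot C)\le n$ which meets $X^0$ and is not contained in a fiber of $\tau$.
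\end{lem}

\begin{proof}
We are free to shrink $T$, and $X^0$ with it. Let $(Y,\Delta_Y)\to(X,\Delta)$ be a crepant dlt modification \cite[Corollary 1.36]{kol13}. Among $Y$ and the log canonical centers of $(Y,\Delta_Y)$, choose one that dominates $T$ and is minimal with this property. By adjunction \cite[Theorem 4.19]{kol13} it carries a dlt pair structure whose log canonical centers are log canonical centers of $(Y,\Delta_Y)$. Taking a small $\bQ$-factorialization \cite[Corollary 1.37]{kol13}, we get a $\bQ$-factorial dlt pair $(S,\Delta_S)$ and a morphism $\psi:S\to X$ such that
\[
 K_S+\Delta_S\sim_\bQ-\psi^*L,
\]
the open set $S^0=\psi^{-1}(X^0)$ is proper and surjective over $T$, and no component of $\lfloor\Delta_S\rfloor$ dominates $T$.

Since $\dim T>0$, there is a prime divisor $G_0\subseteq S$ that does not dominate $T$. Choose an effective Cartier divisor $N\sim kL$ on $X$ that contains $\psi(G_0)$ but not $\psi(S)$, so that $\psi^*N\ge G_0$. Let $A\sim_\bQ\psi^*L$ be a general effective $\bQ$-divisor with small coefficients. Then $(S,\Delta_S+A)$ is log canonical. For rational $0<\eta\ll1$, the boundary
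\[
 \Theta=\Delta_S-\tfrac12\lfloor\Delta_S\rfloor+(1-k\eta)A+\eta(\psi^*N-G_0)
\]
is klt, and
\[
 K_S+\Theta\sim_\bQ-G,\qquad\textrm{where }G=\tfrac12\lfloor\Delta_S\rfloor+\eta G_0.
\]
The divisor $G$ is effective and nonzero, and after shrinking $T$ it is disjoint from $S^0$.

By \cite[Corollary 1.3.3]{bchm} there is a $(K_S+\Theta)$-minimal model program that ends with a Mori fiber space. Let $\theta:S'\to B$ be the first extremal contraction in this program, possibly the final one, that contracts a curve meeting $S^0$. The earlier steps are isomorphisms on $S^0$, so we regard $S^0$ as an open subset of $S'$. Let $\Delta'$, $A'$, $G'$ be the push-forwards of $\Delta_S$, $A$, $G$ to $S'$. As $K_S+\Delta_S+A\sim_\bQ0$, the pair $(S',\Delta'+A')$ is log canonical and $-(K_{S'}+\Delta')\sim_\bQ A'$.

Let $C'$ be any curve that is contracted by $\theta$ and meets $S^0$. Then $(G'\cdot C')>0$, so $C'\not\subseteq S^0$. The fibers of $S^0\to T$ are complete, so $C'\cap S^0$ is not mapped to a point of $T$. Hence the closure $C$ of $\psi(C'\cap S^0)$ is a curve that meets $X^0$ and is not contained in a fiber of $\tau$. Since $A$ is nef, the negativity lemma shows that on the normalized graph of $S\dashrightarrow S'$ the pull-back of $A'$ minus that of $A$ is effective. This difference is zero over $S^0$. Therefore
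\begin{equation}\label{eq:compare}
 (-(K_{S'}+\Delta')\cdot C')=(A'\cdot C')\ge(L\cdot C)>0.
\end{equation}
In particular $-(K_{S'}+\Delta')$ is $\theta$-ample.

Let $F$ be a positive-dimensional component of a fiber of $\theta$ that meets $S^0$. If $\dim F=n$, then $F=S'$ and $\theta$ contracts the curves in the fibers of $S^0\to T$. Such curves exist as $\dim T<n$, but we have just seen that they are not contracted. So $\dim F\le n-1$. By Lemma \ref{lem:length} we can choose $C'$ rational with $(-(K_{S'}+\Delta')\cdot C')\le n$, and \eqref{eq:compare} shows that $C$ is as required.
\end{proof}

\begin{emp}[\emph{Proof of Theorem \ref{thm:chain}}]
Call two points equivalent if they are joined by a chain of rational curves, each of $L$-degree at most $n$. The rational chains of $L$-degree at most $n$ form a proper family. So by \cite[IV.4.16]{kol96} there are a dense open set $X^0\subseteq X$ and a proper surjective morphism $\tau:X^0\to T$ whose fibers are equivalence classes. As $X\not\cong\bP^n$, Theorem \ref{mainthm} shows that every class has positive dimension, so $\dim T<n$. If $\dim T>0$, the curve given by Lemma \ref{lem:horizontal} joins points of different fibers, which is absurd. Hence $T$ is a point. Then $X^0$ is complete, so $X^0=X$ is a single class.\qed
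\end{emp}

\begin{emp}[\emph{Proof of Corollary \ref{cor:subscheme}}]
If a curve $C$ meets $Z$ and is not contained in $\Supp Z$, then its strict transform $\hat C$ on $\mathrm{Bl}_ZX$ has $(E\cdot\hat C)\ge1$, and so
\[
 (L\cdot C)\ge\epsilon(L,Z)(E\cdot\hat C)>n(E\cdot\hat C)\ge n.
\]
Any chain from a point of $Z$ to a point outside $Z$ contains such a curve. Hence $X\cong\bP^n$ by Theorem \ref{thm:chain}. A line in $\bP^n$ has $L$-degree at most $n+1\le2n$. By the same inequality, a line that is not contained in $\Supp Z$ meets $Z$ in a scheme of length at most one. It follows that $\Supp Z$ is a linear subspace, and that $Z$ and $\Supp Z$ have the same tangent space at every point. So $Z$ is reduced.\qed
\end{emp}

\section{Examples}\label{sec4}

The first two examples attain the bound in Theorem \ref{mainthm}. They show that the length at a general point can be far from the Seshadri constant used in \cite{lz}, and also from the least degree of a rational curve used in \cite{fjlr}.

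\begin{expl}\label{ex:quotient}
Suppose that $n+1$ is an odd prime and let $\zeta$ be a primitive $(n+1)$-th root of unity. Let $X$ be the quotient of $\bP^n$ by $\gamma=\mathrm{diag}(1,\zeta,\dots,\zeta^n)$. The action is free in codimension one, so $X$ is a klt Fano variety and $-K_X$ pulls back to $\cO(n+1)$. Let $p$ be the image of a point $x$ with nonzero coordinates, and let $C$ be a curve through $p$. If the preimage of $C$ is reducible, then each component is birational to $C$, and $(-K_X\cdot C)\ge n+1$. If it is irreducible, then its degree is $(-K_X\cdot C)$. This degree is at least $n$, because the orbit of $x$ spans $\bP^n$. The curve $t\mapsto[x_0:tx_1:\dots:t^nx_n]$ attains it. Hence $l(-K_X,p)=n$.

On the other hand, the image of the line through $x$ and $\gamma x$ has degree $n+1$ and is singular at $p$. So $\epsilon(-K_X,p)\le\frac{n+1}2<n$, and $X$ does not appear in the list of \cite[Theorem 3]{lz}.
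\end{expl}

\begin{expl}\label{ex:small}
Let $n\ge2$ and let $X=(x_0x_{n+1}=f(x_1,\dots,x_n))\subseteq\bP(1^{n+1},e)$, where $f$ is a general form of degree $e+1$. Then $-K_X=\cO_X(n)$, and $\epsilon(-K_X,p)=n$ at a general point by \cite[Theorem 3]{lz} and its proof. Thus $l(-K_X,p)=n$ by Theorem \ref{mainthm}. However, the divisor $(x_0=0)$ is covered by weighted lines $\bP(1,e)$. Their anti-canonical degree is $n/e$, which tends to $0$ as $e$ grows.
\end{expl}

\begin{expl}\label{ex:nonlc}
Let $X$ be a ruled surface over an elliptic curve, with fiber $F$ and a section $C_0$ such that $(C_0^2)=-e<0$. Take $\Delta=\frac32C_0$. Then $L=-(K_X+\Delta)\equiv\frac12C_0+eF$ has $(L\cdot F)=\frac12$ and $(L\cdot C_0)=\frac e2$. So $L$ is ample and $\epsilon(L,F)=\frac e2$, which exceeds $\dim X$ for $e\ge5$. Yet $X$ is not rationally chain connected. Thus, in contrast with Theorem \ref{mainthm}, the assumption on singularities cannot be dropped from Theorem \ref{thm:chain} or Corollary \ref{cor:subscheme}.
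\end{expl}

\begin{rem}
We leave two questions open. The first is to classify the Fano varieties with $l(-K_X,p)=n$ at a general point; by Example \ref{ex:quotient}, the answer is longer than the one for Seshadri constants. The second is whether Theorem \ref{mainthm} holds in positive characteristic. Lemma \ref{lem:count} does, but the later steps use generic smoothness and the minimal model program.
\end{rem}

\end{document}
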